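\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\numberwithin{equation}{subsection}
\def\A{\mathbb{A}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\GL{\mathrm{GL}}\def\disc{\mathrm{disc}}\def\Tr{\mathrm{Trans}}
\def\tG{\widetilde G}\def\tH{\widetilde H}\def\tp{\widetilde\pi}\def\tps{\widetilde\psi}
\def\hp{\widehat\psi}\def\Sb{\overline S}\def\<{\langle}\def\>{\rangle}

\title{Endoscopic Classification of Representations:\\ Unitary Similitude Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This paper classifies the representations of unitary similitude groups, locally and in the discrete automorphic spectrum. Let $G$ be an inner form of the quasi-split unitary group in $n$ variables attached to a quadratic extension $E/F$, and let $\tG$ be its group of similitudes. For odd $n$ the two groups differ only by the centre. For even $n$, a representation of $\tG$ carries signs at the non-split places which base change to $\GL(n)$ does not detect. Describing the discrete spectrum of $\tG$ amounts to describing that of $G$ together with the action of $G_{\mathrm{ad}}(F)=\tG(F)/E^\times$ on automorphic forms.

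We construct the $A$-packets of $\tG$ for all real and $p$-adic parameters, with their character identities (Theorem \ref{thm:local}). We then prove Arthur's multiplicity formula for every discrete parameter, generic or not, and every inner form (Theorem \ref{thm:global}). For the similitude group of a hermitian space this is the whole discrete spectrum. These results refine the statements of Theorems 1.6.1 and 1.7.1 of Kaletha, M\'inguez, Shin and White \cite{KMSW}. A new phenomenon appears: multiplicity two occurs for every even $n\ge4$.

For unitary groups the classification is due to Mok \cite{Mok} in the quasi-split case, following Arthur \cite{Art13}, and to \cite{KMSW} for generic parameters of pure inner forms. Non-generic packets were studied by M\oe glin and Renard \cite{Moe11,MR18,MR19}. Chen and Zou \cite{CZ} showed that only discrete parameters occur for hermitian spaces. We use these results in the form listed in \S\ref{ss:input}. They rest on \cite{AGIKMS} and on the weighted fundamental lemma, whose remaining case is treated in the preprint \cite{Hal}.

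Odd unitary similitude groups are handled in \cite{BMN}. In the even case the tempered classification is stated as a conjecture in \cite{WZ}, generic representations are studied in \cite{KKS}, and we know of no multiplicity formula. The closest work is that of Xu on quasi-split symplectic and orthogonal similitude groups \cite{Xu16,Xu18,Xu21a,Xu21b}, which constructs $p$-adic $A$-packets and treats generic global parameters. We follow him in restricting to the isometry group and fixing signs with the stable trace formula.

What gives access to non-generic global parameters is a rigidity statement: an $A$-packet supports only one stable virtual character, up to scalars (Theorem \ref{thm:atom}). For $p$-adic classical groups such statements were recently obtained, under various hypotheses, in \cite{CHL} and \cite{CO}, building on the case of $\GL(n)$ \cite{Lo}. Our $p$-adic inequality is of the same kind as the length estimate of \cite{CO}. We need two further cases which appear to be new: real unitary groups, and the elements of $\tG$ whose similitude factor is not a norm.

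Three things are not proved here. First, we define the lifts of a parameter to $\tG$ through their packets and do not label them by homomorphisms into ${}^L\tG$. Second, the global lift of $\psi'\boxplus\psi''$ should be the endoscopic transfer of the lifts of $\psi'$ and $\psi''$. We prove this only under a local condition, which covers parameters that are cohomological at a non-split real place (Proposition \ref{pro:funct}). Third, for groups defined by division algebras we do not show that non-discrete parameters are absent.

Chapter 0 compares $\tG$ with $G$, and Chapter 1 states the main theorems. Chapter 2 proves the rigidity statement, and Chapter 3 applies it to the trace formula. Chapters 4 and 5 prove the local and the global theorem. The appendix produces automorphic representations on which all the signs can be read at once.

\setcounter{section}{-1}
\section{Chapter 0: Unitary Similitude Groups}

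\subsection{Notation}

All fields have characteristic zero. Except in \S\ref{ss:padic}, $n$ is even. Let $G^*$ be the quasi-split unitary group of rank $n$ (that is, in $n$ variables), with a fixed Whittaker datum. Inner forms $G$ are rigidified as extended pure inner twists \cite[\S0.3]{KMSW}. Locally, when $E$ is a field, these are the pure inner forms, given by hermitian spaces. We write $e(G)$ for the Kottwitz sign, $\mathrm{sim}$ for the similitude character of $\tG$, and $\omega=\omega_{E/F}\circ\mathrm{sim}$. The centre of $\tG$ is $Z=\mathrm{Res}_{E/F}\mathbb G_m$. For $n=0$ we put $\tG=\mathbb G_m$.

Let $F$ be local, and identify groups with their $F$-points. Put $\tG^+=ZG=\ker\omega$ and $\tG^-=\tG\smallsetminus\tG^+$. The coset $\tG^-$ is non-empty exactly when $E$ is a field and either $F$ is $p$-adic or $G=U(\frac n2,\frac n2)$.

Let $\pi$ be an irreducible representation of $G$. Extend it to $\tG^+$ by a character $\chi$ of $Z$, and let $\Theta^+_\pi$ be its character. Call $\pi$ \emph{fixed} if there is $g\in\tG^-$ with $\pi^g\simeq\pi$. A fixed $\pi$ has two extensions $\tp$ and $\tp\otimes\omega$ to $\tG$. Their characters on $\tG^-$ are opposite, and we denote them by $\pm\Theta^-_{\tp}$. If $\pi$ is not fixed, $\tp$ denotes the irreducible representation induced from $\tG^+$. Its character vanishes on $\tG^-$.

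\subsection{Endoscopy}\label{ss:endo}

We also need products $H=G_1\times\dots\times G_k$ of unitary groups of even ranks $n_j$. Let $\tH\subset\prod\tG_j$ be the subgroup on which the similitude characters agree, with $Z$ embedded diagonally. The notation above extends to $\tH$.

The elliptic endoscopic groups of $\tH$ are the analogous groups $\tH'$ for $H'=\prod U(n_j')\times U(n_j'')$ with $\sum n_j''$ even \cite[\S2.3]{Mor}. When all $n_j'$, $n_j''$ are even we use $L$-embeddings that are trivial on $W_E$, so that transfer commutes with the action of $Z$.

Matching elements have the same similitude factor, and the transfer factors of $H$, $\tH$ and $\prod\tG_j$ are compatible with restriction \cite[\S3]{Xu16}. Hence the transfer $\Tr$ of virtual characters treats $\tH^+$ and $\tH^-$ separately and is computed factor by factor. On $\tH^+$ it is the transfer for $H$. Finally, for the endoscopic datum of $G$ defined by $s\in\GL(n,\C)$,
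\begin{equation}\label{eq:conj}
\Delta(\gamma',g\gamma g^{-1})=\det(s)\,\Delta(\gamma',\gamma),\qquad g\in\tG^-.
\end{equation}

\subsection{Automorphic forms}\label{ss:aut}

Let $F$ be a number field and $\chi$ a unitary Hecke character of $E$. For a finite set $V$ of places, let $\tH(\A)^V$ consist of the $g$ with $g_v\in\tH_v^-$ exactly for $v\in V$. The kernel $\tH(\A)^0$ of $\omega$ has index two. It is the union of these cosets for $|V|$ even.

\begin{lem}\label{lem:ind}
The action of $H(\A)$ on $L^2(H(F)\backslash H(\A),\chi)$ extends naturally to $\tH(\A)^0$, and
$L^2(\tH(F)\backslash\tH(\A),\chi)$ is induced from this representation of $\tH(\A)^0$.
\end{lem}
\begin{proof}
If $\omega(g)=1$, then $\mathrm{sim}(g)$ is a norm times some $a\in F^\times$. This $a$ is a similitude factor everywhere locally, hence globally, since $\ker^1(F,H)=1$. So $\tH(\A)^0=\tH(F)Z(\A)H(\A)$. By the Hasse norm theorem, $\tH(F)\cap Z(\A)H(\A)=Z(F)H(F)$. Restriction therefore identifies the $\chi$-equivariant functions on $\tH(F)\backslash\tH(\A)^0$ with those on $H(F)\backslash H(\A)$.
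\end{proof}

Suppose that $\pi$ occurs exactly once in the discrete spectrum of $H$. Let $T(\pi)$ be the set of places at which $\pi_v$ is fixed, and choose an extension $\tp_v$ at each of them. For $V\subset T(\pi)$ of even cardinality, $\tH(\A)^V$ acts on $\pi$ by $\bigotimes\tp_v$ times a sign $\sigma_V(\pi)$. The map $V\mapsto\sigma_V(\pi)$ is a homomorphism for symmetric difference. The sign is also multiplicative over the factors of $H$. The problem is to show that it does not depend on $\pi$.

\section{Chapter 1: Parameters and the Main Theorems}

\subsection{Parameters}

Let $E/F$ be a quadratic extension of local fields. A \emph{parameter} $\psi$ is an $n$-dimensional conjugate-symplectic representation of $L_E\times\mathrm{SL}_2(\C)$ whose real exponents lie in $(-\frac12,\frac12)$. The symbols $S_\psi$, $s_\psi$ and $\phi_\psi$ have their usual meaning \cite[\S1.2]{KMSW}. We write $S_b$ for the $b$-dimensional irreducible representation of $\mathrm{SL}_2$, and $\star$ for the conjugate dual.

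An irreducible summand is \emph{good} if it is conjugate-symplectic. Then $\psi=\psi_0\oplus\tau\oplus\tau^\star$, where $\psi_0$ is the sum of the good summands. We say that $\psi$ has \emph{good parity} if $\psi=\psi_0$. We call $\psi$ \emph{even} if all its good summands have even dimension, that is, if $\det$ is trivial on $S_\psi$. The same term applies to $L$-parameters, and $\psi$ is even if and only if $\phi_\psi$ is. For $s\in S_\psi$ with $s^2=1$, let $\psi_\pm$ be its eigenspaces.

Over a number field, a \emph{discrete parameter} is a sum $\psi=\boxplus_{i=1}^r\mu_i\boxtimes S_{b_i}$ of distinct conjugate-symplectic simple components, with $\mu_i$ cuspidal. Then $S_\psi=\{\pm1\}^r$, and Arthur's character $\epsilon_\psi$ is defined on $\Sb_\psi=S_\psi/\{\pm1\}$. Let $T(\psi)$ be the set of non-split places at which $\psi_v$ is even.

\subsection{Results on unitary groups}\label{ss:input}

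\textbf{(U1)} \cite{Mok,KMSW,Moe11,MR18,MR19} For each local pure inner form $G$ there is a finite set $\Pi_\psi(G)$ of inequivalent irreducible representations, with characters $\<\cdot,\pi\>$ of $\pi_0(S_\psi)$. Their value at $-1$ is the Kottwitz invariant of $G$. Put
\[\Theta_{\psi,G}(s)=e(G)\sum_{\pi\in\Pi_\psi(G)}\<ss_\psi,\pi\>\Theta_\pi,\qquad\Theta_\psi=\Theta_{\psi,G^*}(1).\]
Then $\Theta_\psi$ is stable, its twisted transfer is the twisted character of the representation $\pi_\psi$ of $\GL(n,E)$, and $\Theta_{\psi,G}(s)=\Tr(\Theta_{\psi_+}\otimes\Theta_{\psi_-})$. For tempered $\psi$ this is the local Langlands correspondence.

The packet $\Pi_\psi(G^*)$ contains the $L$-packet of $\phi_\psi$, compatibly with characters. In particular it has a member $\pi^0$ in that $L$-packet with trivial character. For unramified data $\pi^0$ is the only spherical member. Induction $\pi\mapsto\tau\rtimes\pi$ is a bijection $\Pi_{\psi_0}\to\Pi_\psi$ preserving characters. (For real $F$ and non-unitary $\tau$, one also uses irreducibility of induction along non-integral roots \cite{SV}.) At split places the same identities hold, with packets of at most one element \cite[\S1.6.3]{KMSW}.

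\medskip\noindent
\textbf{(U2)} \cite{MR19} Let $F$ be real and $\psi=\bigoplus(z/\bar z)^{t_k}\boxtimes S_{b_k}$ of good parity, with $t_1\ge t_2\ge\cdots$. The members of the packets are the non-zero weakly fair modules $A_{\mathfrak q}(\lambda)$ with Levi subgroup $\prod U(p_k,q_k)$, $p_k+q_k=b_k$. Distinct signatures give inequivalent members, and none vanishes if the infinitesimal character is regular. On the $k$-th generator $e_k$ of $\pi_0(S_\psi)$, the character is $(-1)^{q_k+b_k(b_1+\dots+b_{k-1})}$ times a sign depending only on $b_k$.

\medskip\noindent
\textbf{(U3)} Let $F$ be $p$-adic. The constituents of a standard module have the same infinitesimal parameter \cite{Moe07,BMHN}. Jacquet functors and, up to sign, the Aubert involution commute with ordinary and twisted transfer \cite{Hir,Xu17,AGIKMS}. If $\psi$ is a sum of distinct good $\xi\boxtimes S_b$ with $\xi$ a character, then every character of $S_\psi$ occurs on one of the two pure inner forms \cite{AGIKMS,MR18}.

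\medskip\noindent
\textbf{(U4)} Globally, the Hecke eigenvalues of a discrete automorphic representation of $G$, or of a Levi subgroup, are those of an $A$-parameter \cite[Cor.~3.3.2]{KMSW}, \cite{BR}. For hermitian spaces the parameter of a discrete automorphic representation of $G$ is discrete \cite[Thm.~2.1]{CZ}. For discrete $\psi$ and any $G$, the space $L^2_{\disc,\psi}(G)$ is the sum of the $\pi\in\bigotimes_v\Pi_{\psi_v}(G_v)$ with $\<\cdot,\pi\>=\epsilon_\psi$. Indeed, no proper Levi subgroup contributes (see \S\ref{ss:exp}), so this follows from \cite[Prop.~3.6.1]{KMSW} and (U1), as in \cite[\S2.3]{MR18}. The product formula for transfer factors is in \cite{KT}.

\medskip
By \eqref{eq:conj} and (U1), conjugation by $g\in\tG^-$ preserves $\Pi_\psi(G)$, and
\begin{equation}\label{eq:det}
\<s,\pi^g\>=\det(s)\<s,\pi\>.
\end{equation}
So no member is fixed unless $\psi$ is even. A member of an $L$-packet $\Pi_\phi(G^*)$ is fixed if and only if $\phi$ is even.

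\subsection{The main local theorem}

Let $\chi$ be a character of $E^\times$ extending the central character of $\Pi_\psi$.

\begin{thm}\label{thm:local}
Let $\psi$ be even. For every pure inner form $G$ and every fixed $\pi\in\Pi_\psi(G)$ one can choose an extension $\tp$ with central character $\chi$, so that the distributions
\[\Theta^-_{\psi,G}(s)=e(G)\sum_{\pi\ \mathrm{fixed}}\<ss_\psi,\pi\>\Theta^-_{\tp}\]
have the following properties.
\begin{enumerate}
\item $\Theta^-_\psi=\Theta^-_{\psi,G^*}(1)$ is stable.
\item For $s\in S_\psi$ with $s^2=1$ there is a sign $t(s)$, independent of $G$, such that
\[\Tr(\Theta^-_{\psi_+}\otimes\Theta^-_{\psi_-})=t(s)\,\Theta^-_{\psi,G}(s).\]
For $s=1$ this means $\Tr(\Theta^-_\psi)=\Theta^-_{\psi,G}(1)$.
\end{enumerate}
There are exactly two such choices, and twisting by $\omega$ exchanges them.
\end{thm}

We call such a choice a \emph{lift} $\tps$ of $\psi$. If $\psi$ is not even, or at a split place, there is nothing to choose and we say that the lift is unique. In all cases put $\Pi_{\tps}(\tG)=\{\tp:\pi\in\Pi_\psi(G)\}$. By \eqref{eq:det}, $\<s,\tp\>=\<s,\pi\>$ is well defined for $s\in S_\psi\cap\ker\det$.

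Together with (U1) on $\tG^+$, the theorem says that these packets are stable and satisfy the endoscopic character identities on all of $\tG$. The sign $t(s)$ records which of the two lifts of $\psi$ is the transfer of the given lifts of $\psi_\pm$.

\subsection{The main global theorem}

Let $\psi$ be discrete, and let $\chi$ be a unitary Hecke character of $E$ extending its central character. Write $L^2_{\disc,\psi}(\tG,\chi)$ for the part of the discrete spectrum that lies over $L^2_{\disc,\psi}(G)$. For a family $\tps=(\tps_v)$ of lifts, let $\Pi_{\tps}(\tG,\epsilon_\psi)$ be the set of $\tp$ in the restricted product of the $\Pi_{\tps_v}(\tG_v)$ with $\<\cdot,\tp\>=\epsilon_\psi$ on $S_\psi\cap\ker\det$.

\begin{thm}\label{thm:global}
There is a family $\tps$ of lifts, unique up to simultaneous twisting by $\omega$, such that for every inner form $G$
\[L^2_{\disc,\psi}(\tG,\chi)\simeq\bigoplus_{\tp\in\Pi_{\tps}(\tG,\epsilon_\psi)}
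\begin{cases}\tp\oplus(\tp\otimes\omega)&\text{if all components of $\psi$ have even dimension,}\\ \tp&\text{otherwise.}\end{cases}\]
If $G$ is the unitary group of a hermitian space, these spaces exhaust $L^2_{\disc}(\tG,\chi)$.
\end{thm}

\begin{cor}\label{cor:two}
The multiplicities in $L^2_{\disc,\psi}(\tG,\chi)$ are at most two. For every $E/F$ and every even $n\ge4$, the value two occurs for $\tG^*$.
\end{cor}

\section{Chapter 2: Stable Characters Supported on a Packet}

\subsection{Statement and first reductions}\label{ss:red}

In this chapter $F$ is local, $E$ is a field and $G=G^*$. The coset $\tG^-$ is treated under the following assumption, which the induction of Chapter 4 will supply.

\begin{hypo}\label{hyp}
Theorem \ref{thm:local} holds in ranks less than $n$. In rank $n$, extensions satisfying parts 1 and 2 exist for all even parameters.
\end{hypo}

\begin{thm}\label{thm:atom}
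\begin{enumerate}
\item A stable linear combination of the $\Theta_\pi$, $\pi\in\Pi_\psi(G)$, is a multiple of $\Theta_\psi$.
\item Assume Hypothesis \ref{hyp}, and let $\psi$ be even. A stable linear combination of the $\Theta^-_{\tp}$, with $\pi\in\Pi_\psi(G)$ fixed, is a multiple of $\Theta^-_\psi$.
\end{enumerate}
\end{thm}

For an $L$-parameter $\phi$, let $N(\phi)$ be the sum of the squares of its $n$ real exponents. Put $N(\pi)=N(\phi)$ for $\pi\in\Pi_\phi$. The constituents of a standard module other than its Langlands quotient have strictly smaller $N$, both for $G$ and for $\GL(n,E)$. We call terms with smaller $N$ \emph{lower}.

Let $[\phi]$ be the sum of the characters of the standard modules attached to $\phi$. For even $\phi=\phi_0\oplus\tau\oplus\tau^\star$, let $[\phi]^-$ be the character on $\tG^-$ induced from the standard module of $\tau$ and from $\Theta^-_{\phi_0}$. It is defined up to sign.

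\begin{lem}\label{lem:span}
The $[\phi]$ span the stable virtual characters of $G$. If $F$ is $p$-adic and Hypothesis \ref{hyp} holds, the $[\phi]^-$ span the stable virtual characters on $\tG^-$ with central character $\chi$.
\end{lem}
\begin{proof}
The real case is Shelstad's \cite[Lemma 18.11]{ABV}. In the $p$-adic case we treat $\tG^-$; the argument for $G$ is the same. Consider the characters that are induced from a Levi subgroup, where they are transfers of stable elliptic characters from proper elliptic endoscopic groups. By \cite[\S6]{Art96} and \cite[Ch.~XI]{MW16}, no non-zero combination of these is stable.

The virtual characters on $\tG^-$ are spanned by those induced from the standard module of $\tau$ and from $\Theta^-_{\phi_0,G_0}(s)$. Here $\phi$ runs over the even parameters, $G_0$ is the unitary factor of the Levi subgroup, and $s$ runs over $\pi_0(S_{\phi_0}/\pm1)$. The terms with $s=1$ are the stable characters $[\phi]^-$.

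For $s\ne1$, the summands of odd multiplicity in the two eigenspaces $\phi_\pm$ of $s$ form non-zero discrete parameters $\phi_\pm^d$. By Theorem \ref{thm:atom} in smaller rank, $\Theta^-_{\phi_\pm}$ is induced from $\Theta^-_{\phi^d_\pm}$, up to sign. The latter is elliptic. By Theorem \ref{thm:local}(2), the term for $s$ is therefore of the kind just described.
\end{proof}

We now reduce Theorem \ref{thm:atom} to good parity. Let $X=\tau\rtimes X_0$ be stable and non-zero. Expand $\tau$ and $X_0$ in standard modules. No twist occurring in the infinitesimal parameter of $\tau$ can occur in that of a parameter of good parity. So the products of these standard modules are standard, and $X=\sum_mc_m\,m\rtimes X_0$, where distinct $m$ involve disjoint sets of standard modules. Lemma \ref{lem:span} says that stability is a condition on each $\phi$ separately, and it follows that $X_0$ is stable.

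The real case of part 2 is now immediate. Conjugation by $g\in\tG^-$ exchanges $p_k$ and $q_k$ in (U2), so only one member is fixed.

Let $\psi$ have good parity and infinitesimal parameter $\lambda$. Every conjugate self-dual $\phi$ with infinitesimal parameter $\lambda$ is a parameter of $G$. The twisted transfer of $[\phi]$ is the twisted character of the standard module $I(\phi)$ of $\GL(n,E)$. So the lattice spanned by these $[\phi]$ has a second basis
\[X_\phi=[\phi]+\text{lower terms},\]
where $X_\phi$ transfers to the twisted character of the irreducible representation $\pi_\phi$. We have $\Theta_\psi=X_{\phi_\psi}$. Hence the members of $\Pi_\psi$ outside the $L$-packet of $\phi_\psi$ are lower.

Subtracting a multiple of $\Theta_\psi$ or $\Theta^-_\psi$, it remains to prove the following:
\begin{equation}\label{eq:goal}
\text{a stable $X$ supported on $\{\pi\in\Pi_\psi:N(\pi)<N(\phi_\psi)\}$ is zero.}
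\end{equation}

\subsection{An inequality}

\begin{lem}\label{lem:window}
Let $\nu_1,\dots,\nu_m\in\frac12\Z$, and let $(b_i)$ be a partition of $m$. Suppose that for all $k\ge1$, every half-open interval of length $k$ contains at most $\sum_i\min(b_i,k)$ of the $\nu_j$. Then $\sum_j\nu_j^2\ge\sum_i(b_i^3-b_i)/12$.
\end{lem}
\begin{proof}
For $\nu\in\frac12\Z$ we have
\[4\nu^2=\sum_{k\ge1}k\left(1_{\nu\notin(-k/2,k/2]}+1_{\nu\notin[-k/2,k/2)}\right).\]
Summing over $j$ gives $4\sum\nu_j^2\ge2\sum_i\sum_{k<b_i}k(b_i-k)=\sum_i(b_i^3-b_i)/3$.
\end{proof}

\subsection{The $p$-adic case}

We view $\phi$ as a multisegment on the lines $\rho|\cdot|^x$, for $\rho$ irreducible and conjugate self-dual. Let $\widehat\phi$ be its Zelevinsky dual. Let $\hp$ be obtained from $\psi$ by exchanging the two $\mathrm{SL}_2$ factors, so that $\widehat{\phi_\psi}=\phi_{\hp}$. Let $|\lambda|^2$ be the sum of the squares of the exponents of $\lambda$.

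On each line, $\phi$ is the orbit of an operator of degree $1$ on a graded space. By \cite{MW86}, $\widehat\phi$ is the orbit of a generic operator of degree $-1$ commuting with it.

\begin{lem}\label{lem:unc}
We have $N(\phi)+N(\widehat\phi)\ge|\lambda|^2$, with equality for $\phi=\phi_\psi$.
\end{lem}
\begin{proof}
Work on one line and divide by $\dim\rho$. If the segments of $\widehat\phi$ have lengths $\ell_i$, then $|\lambda|^2-N(\widehat\phi)=\sum(\ell_i^3-\ell_i)/12$.

Let $x$ represent $\phi$, and let $h$ be the neutral element of a graded $\mathfrak{sl}_2$-triple through $x$. The exponents of $\phi$ are the eigenvalues of $\nu=\lambda-h/2$. The generic commuting operator $y$ has Jordan type $(\ell_i)$. It lowers $\lambda$ by $1$. It does not lower $h$, because it commutes with $x$. So it lowers $\nu$ by at least $1$.

The eigenvalues of $\nu$ in a half-open interval of length $k$ thus define a subquotient killed by $y^k$. Its dimension is at most $\dim\ker y^k=\sum\min(\ell_i,k)$. Now apply Lemma \ref{lem:window}. For $\phi_\psi$, the equality is checked on each summand $\rho\boxtimes S_a\boxtimes S_b$.
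\end{proof}

\begin{lem}\label{lem:even}
If $\phi$ is even, so is $\widehat\phi$.
\end{lem}
\begin{proof}
Only lines with $\dim\rho$ odd and integral exponents matter. Evenness means that these lines carry no self-dual segment.

Give the graded space $W=\bigoplus W_i$ a symmetric form pairing $W_i$ with $W_{-i}$. We may assume $W_0\ne0$. The self-dual multisegments correspond to the orbits of $L=O(W_0)\times\prod_{i>0}\GL(W_i)$ on $\mathfrak{so}(W)_1$. The stabilizer meets $L\smallsetminus L^\circ$ exactly when there is a self-dual segment. So $\phi$ is even if and only if its orbit splits into two $L^\circ$-orbits.

Pyasetskii's duality \cite{Pya} between $L^\circ$-orbits on $\mathfrak{so}(W)_{\pm1}$ commutes with $L$. It therefore induces a permutation $\phi\mapsto\phi^*$ of the self-dual multisegments which preserves evenness. The commutant in $\mathfrak{so}(W)_{-1}$ lies in the commutant in $\mathfrak{gl}(W)_{-1}$, so $\phi^*$ lies in the closure of $\widehat\phi$. Both maps are permutations of one finite set. Summing the dimensions of the orbits gives $\phi^*=\widehat\phi$.
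\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} for $p$-adic $F$]
By Lemma \ref{lem:span} the space of such $X$ is defined over $\mathbb Q$. If it is non-zero, it contains an integral $X$ whose coefficients are not all even. Reduce these coefficients modulo $2$. This removes the signs of the extensions, and gives a non-zero formal sum $\overline X$ of members of $\Pi_\psi$.

For a virtual character $Y$ of $G$, let $\overline Y$ be its reduction modulo $2$. In part 2 of the theorem, also delete the terms that are not fixed. Then $[\phi]^-$ reduces to $\overline{[\phi]}$. Moreover, in part 2 we have $\overline{[\phi]}=0$ if $\phi$ is not even, since $g$ then permutes the standard modules of $\phi$ freely. By Lemma \ref{lem:span} and triangularity,
\[\overline X=\sum_{\phi\in\Phi}\overline{X_\phi}\]
for a non-empty set $\Phi$, consisting of even parameters in part 2. The $L$-packet of an element of $\Phi$ with maximal $N$ lies in the support of $\overline X$. So $N(\phi)<N(\phi_\psi)$ for all $\phi\in\Phi$.

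The Aubert involution permutes the irreducible representations up to sign and commutes with $g$. By (U3) it sends $X_\phi$ to $\pm X_{\widehat\phi}$, and so $\Pi_\psi$ to $\Pi_{\hp}$. Thus $\sum_\Phi\overline{X_{\widehat\phi}}$ is supported on $\Pi_{\hp}$. In part 2 the $\widehat\phi$ are even by Lemma \ref{lem:even}. The same argument now gives $N(\widehat\phi)\le N(\phi_{\hp})$ for $\phi\in\Phi$. Adding the two inequalities contradicts Lemma \ref{lem:unc}.
\end{proof}

\subsection{The real case}

Here translation functors replace the Aubert involution. Write the character $z^x\bar z^{-y}$, for $x,y\in\frac12+\Z$, as a variable $m_{xy}$. A parameter $\phi$ of $\GL(n,\C)$ is then a monomial $m^\phi$, and $N(\phi)=\sum(x-y)^2/4$. Principal series identify the relevant Grothendieck group with the polynomials of degree $n$, and $\pi_\phi=m^\phi+\text{lower terms}$.

Fix an interval $I$ of at least $n$ half-integers containing the entries of $\lambda$. For $x,x+1\in I$, let $E_x$ and $F_x$ be the translation functors that replace one entry $x$ of the holomorphic infinitesimal character by $x+1$, and conversely. They act on the first index of the $m_{xy}$ as the Chevalley generators of $\mathfrak{gl}(\C^I)$. The divided power $E_x^{(k)}$ is a summand of tensoring with $\Lambda^k\C^n$. Let $E'_x$ be the analogous functors for the second index. They commute with the unprimed ones, and the twisting automorphism $\theta$ exchanges the two families.

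The twisted character of $\Lambda^k\otimes(\Lambda^k)^\theta$ at an element is the character of $\Lambda^k$ at its norm. Hence twisted transfer carries the translation functor $E_x^{(k)}$ of $G$ to $E_x^{(k)}E_x'^{(k)}$.

We use the following fact \cite[\S\S5.2, 7.4]{CR}. Let $\pi$ be irreducible, and let $k$ be maximal with $E_x^k\pi\ne0$. Then $E_x^{(k)}\pi$ is irreducible and determines $\pi$, and $\pi$ is a subquotient of $F_x^kE_x^{(k)}\pi$. In particular, passing to $E_x^{(k)}\pi$ does not change the maximal $k$ for $E'_x$.

\begin{proof}[Proof of \eqref{eq:goal} for real $F$]
Suppose that $X=\sum_{\phi\in\Phi}c_\phi X_\phi$, with $\Phi\neq\emptyset$ and all $c_\phi\ne0$. As before, $N(\phi)<N(\phi_\psi)=\sum(b_i^3-b_i)/12$ on $\Phi$.

If some $E_x$ does not kill all the $\pi_\phi$, apply $E_x^{(k)}E_x'^{(k)}$ with $k$ maximal over $\Phi$. The surviving terms go to distinct irreducible representations, so the result is non-zero. Repeat this step. The sum of the entries increases and the entries stay in $I$, so the process stops. We obtain a non-zero translate of $X$, with infinitesimal character $\mu$. We also obtain $\phi\in\Phi$ such that the corresponding translate $\pi'$ of $\pi_\phi$ is irreducible and killed by all $E_x$.

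Some member of $\Pi_\psi$ has a non-zero translate with infinitesimal character $\mu$. By (U2) and the tensor identity, this translate has the infinitesimal character of a finite-dimensional representation of $\prod\GL(b_i)$. So $\mu$ is a union of sets of $b_i$ distinct entries. Any $k$ values therefore have total multiplicity at most $\sum\min(b_i,k)$ in $\mu$.

The class of $\pi'$ is a highest weight vector of weight $\mu$. So the same bound holds for every weight of the $\mathfrak{gl}(\C^I)$-module that it generates. Now $\pi_\phi$ is a subquotient of a translate of $\pi'$. By exactness, the bound holds for every weight of the module $M$ generated by $\pi_\phi$.

Take a half-open interval of length $k$, and cut it into $k$ half-open unit intervals. Group the factors $m_{xy}$ of $m^\phi$ according to the unit interval that contains $(x-y)/2$, and put each remaining factor in a group of its own. Index the non-empty groups $\phi_j$ by elements $j\in I$. No group contains both $m_{xy}$ and $m_{x'y'}$ with $x<x'$ and $y>y'$. So each $\phi_j$ minimizes $N$ among the monomials with the same multiset of first indices and the same multiset of second indices.

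Substitute $\sum_ju_{jx}m_{jy}$ for $m_{xy}$ in $\pi_\phi$. The coefficient of any monomial in the $u_{jx}$ lies in $M$. Consider the term
\[\prod_j\prod_{m_{xy}\in\phi_j}u_{jx}m_{jy}.\]
By minimality, no lower monomial of $\pi_\phi$ contributes to it, and $m^\phi$ contributes positively. So $M$ has a weight in which $j$ has multiplicity $|\phi_j|$. The interval thus contains at most $\sum\min(b_i,k)$ exponents of $\phi$. Lemma \ref{lem:window} gives $N(\phi)\ge N(\phi_\psi)$, a contradiction.
\end{proof}

\section{Chapter 3: The Trace Formula}

\subsection{The two expansions}\label{ss:exp}

Let $F$ be a number field and $H=\prod G_j$. Let $\psi=(\psi_1,\dots,\psi_k)$, where $\psi_j$ is a parameter of $G_j$. We assume that $\boxplus\psi_j$ is discrete and that all its components have even dimension. Put $\Sb_\psi=\prod\Sb_{\psi_j}$ and $T(\psi)=\bigcap T(\psi_j)$.

We use the stabilized discrete part of the trace formula for $\tH$ with central character $\chi$ \cite{Art03}, decomposed by Hecke eigenvalues as in \cite[\S3.3]{Art13}. Its $\psi$-part collects all eigenvalues lying over those of $\psi$.

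A contribution from a proper Levi subgroup would give $\boxplus\psi_j$ the form $\psi'\boxplus\psi'^\star\boxplus\psi''$, by (U4) and the theorem of Jacquet and Shalika. This is impossible for a discrete parameter. So the spectral side is the trace on $L^2_{\disc,\psi}(\tH,\chi)$.

The stable distributions are defined recursively from the spectral sides. The same theorem therefore shows that the endoscopic terms come from decompositions $\psi_j=\psi_{j,+}\boxplus\psi_{j,-}$. They are thus indexed by $s\in\Sb_\psi$, and they involve only factors of even rank. Write $\tH_s$ and $\psi_s$ for the endoscopic group and parameter attached to $s$. Terms exchanged by an outer automorphism of $\tH_s$ are equal, and we let $\iota(s)$ be their total coefficient. It does not depend on the inner form.

Let $V\subset T(\psi)$ be finite of even cardinality, and restrict all distributions to $\tH(\A)^V$. Let $\Theta^V_\pi$ be the product of the $\Theta^-_{\tp_v}$ for $v\in V$ and the $\Theta^+_{\pi_v}$ for $v\notin V$. By Lemma \ref{lem:ind} and (U4), the spectral side is
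\begin{equation}\label{eq:spec}
I^V_H=2\sum_{\<\cdot,\pi\>=\epsilon_\psi,\ V\subset T(\pi)}\sigma_V(\pi)\,\Theta^V_\pi.
\end{equation}
The two terms of the induced trace agree. For $V\neq\emptyset$ this is seen by conjugating at a place of $V$, and for $V=\emptyset$ it follows from \eqref{eq:det}.

Suppose now that Theorem \ref{thm:local} holds in the ranks of the $G_j$, or that $V=\emptyset$. Choose lifts at the places of $V$, and use them to define $\sigma_V(\pi)$. Put
\[\Theta^V_{\psi,H}(s)=\sum_{V\subset T(\pi)}\<ss_\psi,\pi\>\Theta^V_\pi,\]
where $\pi$ runs over the global packet. This is the product of the local distributions of Chapter 1, since $\prod_ve(H_v)=1$.

\begin{pro}\label{pro:tf}
The stable distribution of $\tH^*$ attached to $\psi$ equals $c_V(\psi)\Theta^V_{\psi,H^*}(1)$ on $\tH^*(\A)^V$, for some constant $c_V(\psi)$. For every inner form $H$,
\begin{equation}\label{eq:endo}
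I^V_H=\sum_{s\in\Sb_\psi}\kappa_V(s)\,\Theta^V_{\psi,H}(s),\qquad\kappa_V(s)=\iota(s)\,c_V(\psi_s)\prod_{v\in V}t_v(s).
\end{equation}
\end{pro}
\begin{proof}
We use induction on the dimension of the derived group. By (U1) and Theorem \ref{thm:local}(2), the terms with $s\ne1$ are as stated. The stable distribution is $I^V_{H^*}$ minus these terms. So it is a linear combination of the $\Theta^V_\pi$, with $\pi$ in the global packet.

Restrict it to functions that are units outside a large finite set of places. We obtain a tensor which is stable at each place of that set, and in each factor of $H$. By Theorem \ref{thm:atom} it is a multiple of $\Theta^V_{\psi,H^*}(1)$. The constant does not change when the set grows. Transferring to $H$ gives the term $s=1$.
\end{proof}

Comparing the coefficients of $\Theta^V_\pi$ in \eqref{eq:spec} and \eqref{eq:endo}, we find, for $V\subset T(\pi)$,
\begin{equation}\label{eq:coef}
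\sum_{s\in\Sb_\psi}\kappa_V(s)\<ss_\psi,\pi\>=\begin{cases}2\sigma_V(\pi)&\text{if }\<\cdot,\pi\>=\epsilon_\psi,\\0&\text{otherwise.}\end{cases}
\end{equation}
The $\kappa_V(s)$ do not depend on $H$ or $\pi$. Therefore \emph{$\sigma_V(\pi)$ depends only on $\psi$ and $V$}. We write it $\sigma_V(\psi)$ when an automorphic $\pi$ with $V\subset T(\pi)$ exists.

\subsection{Separated parameters}

Let $v_1$ be a non-split place. We say that $\psi$ is \emph{separated at $v_1$} if the following holds for every sum $\psi'$ of components of $\psi$. Each character of $S_{\psi'}$ is the restriction of $\<\cdot,\pi\>$ for some $\pi\in\Pi_{\psi'_{v_1}}$, on some pure inner form.

\begin{lem}\label{lem:sep}
If $\psi$ is separated at $v_1\notin V$, then $\kappa_V(s)=\sigma_V(\psi)\kappa(s)$, where
$\kappa(s)=2\epsilon_\psi(ss_\psi)/|\Sb_\psi|$. In particular $c_V(\psi)=\sigma_V(\psi)c_\emptyset(\psi)$, and $\iota(s)c_\emptyset(\psi_s)=\kappa(s)$.
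\end{lem}
\begin{proof}
Given a character of $\Sb_\psi$, realize it at $v_1$, and take $\pi_v=\pi^0_v$ on the quasi-split form elsewhere. The Kottwitz invariants are all trivial, so these local forms come from a global one. We have $V\subset T(\pi)$. Now apply Fourier inversion to \eqref{eq:coef}.
\end{proof}

\section{Chapter 4: Globalization and the Local Classification}

We prove Theorem \ref{thm:local} by induction on $n$, for all local fields at once. The case $n=0$ is trivial. The use of an auxiliary co-tempered place follows \cite[Ch.~7]{Art13}.

If $\psi\ne\psi_0$, we induce the extensions chosen for $\psi_0$. Parts 1 and 2 then hold because stability and transfer are compatible with parabolic induction. For the existence statement we may thus assume that $\psi=\bigoplus\delta_i\boxtimes S_{b_i}$ has good parity, with $\delta_i$ irreducible. Twisting by a character of the similitude factor changes $\chi$ at will.

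\subsection{Globalization of a parameter}

\begin{lem}\label{lem:glob}
There are a CM extension $\dot E/\dot F$, non-split places $u,v_1,w$ with $v_1$ and $w$ finite, and a discrete parameter $\dot\psi=\boxplus\mu_i\boxtimes S_{b_i}$, such that:
\begin{enumerate}
\item $\dot E_u/\dot F_u=E/F$ and $\mu_{i,u}=\delta_i$;
\item $\dot\psi$ is separated at $v_1$;
\item $\phi_{\dot\psi_w}$ has no good summand.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\dot E/\dot F$ by \cite[Lemma 4.1.1]{KMSW}. For each $i$, apply \cite[Lemma 4.2.2]{KMSW} to the unitary group of rank $\dim\delta_i$, as in \cite[\S4.3]{KMSW}, with the base change of the required sign.

At $u$ prescribe $\delta_i$. At $v_1$ prescribe a sum of conjugate self-dual characters, all distinct as $i$ varies. If $b_i$ is odd, then $\dim\delta_i$ is even. In that case prescribe at $w$ a principal series from characters of which no unramified twist is conjugate self-dual. At an auxiliary real place take a very regular infinitesimal character.

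The resulting parameter $\mu_i$ is generic, and it is cuspidal because $\delta_i$ is irreducible. Part 2 follows from (U3). Part 3 holds by construction for odd $b_i$. For even $b_i$ it holds because all the exponents of $\phi_{\mu_{i,w}\boxtimes S_{b_i}}$ are non-zero.
\end{proof}

Every $s\in S_\psi$ with $s^2=1$ is conjugate to the image of an element of $S_{\dot\psi}$. Fix an extension of $\pi^0_w$.

\begin{lem}\label{lem:w}
For $s\ne\pm1$, the coefficient of $\Theta^-_{\tp^0_w}$ in $\Tr(\Theta^-_{\dot\psi_{w,+}}\otimes\Theta^-_{\dot\psi_{w,-}})$ is $\pm1$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:span} in smaller rank, each factor is $\pm[\phi]^-$ plus lower terms of the same kind, where $\phi$ is its $L$-parameter. The leading terms are induced from Levi subgroups without a unitary factor. Their product therefore transfers to the standard module of $\pi^0_w$, up to sign. Transfer commutes with induction and preserves temperedness \cite{Art96}, so the other terms remain lower.
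\end{proof}

\subsection{Proof of the main local theorem}

Let $G$ be a pure inner form with $\tG^-\ne\emptyset$. Choose a global pure inner form $\dot G$ with $\dot G_u=G$ which is the trivial twist outside $\{u,v_1\}$. Take $V=\{u,w\}$, and write the stabilization as
\[I^V_{\dot G}=\sum_{s\in\Sb_{\dot\psi}}D_s.\]

For $s\neq1$, the factors of the endoscopic group have rank less than $n$. Proposition \ref{pro:tf} and Lemma \ref{lem:sep} apply to it, and they apply to $\dot G$ itself when $V$ is empty. Hence
\[D_s=\pm\kappa(s)\,\Tr(\Theta^V_{\dot\psi_+}\otimes\Theta^V_{\dot\psi_-}),\]
with a sign independent of $G$.

The term $D_1$ is the transfer of a stable distribution on the quasi-split group. As in Proposition \ref{pro:tf}, that distribution is supported at $v_1$ on the packet of $\dot\psi_{v_1}$. Since $v_1\notin V$, Theorem \ref{thm:atom}(1) applies there. So for every $s$ we have
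\[D_s=\Theta_{\dot\psi_{v_1},\dot G_{v_1}}(s)\otimes D'_s.\]

Let $d_s$ be the coefficient of $\pi^0=\bigotimes_{v\ne u,v_1}\pi^0_v$ in $D'_s$. It is a virtual character on $\tG^-$. For $G=G^*$ the character $d_1$ is stable, and for any $G$ it is the transfer of that stable character. For $s\ne1$, Lemma \ref{lem:w} gives
\begin{equation}\label{eq:ds}
d_s=\pm\kappa(s)\,\Tr(\Theta^-_{\psi_+}\otimes\Theta^-_{\psi_-}),
\end{equation}
again with a sign independent of $G$.

For each character $\eta$ of $S_{\dot\psi}$ whose value at $-1$ is the invariant of $\dot G_{v_1}$, choose a member $\pi_\eta$ of the packet at $v_1$ that realizes it. Let $\pi$ be any fixed irreducible representation of $G$. Let $d_s(\tp)$ be the coefficient of $\Theta^-_{\tp}$ in $d_s$. We compare the coefficients of $\pi\otimes\pi_\eta\otimes\pi^0$, using \eqref{eq:spec} and $e(\dot G_{v_1})=e(G)$:
\[e(G)\sum_s\eta(ss_{\dot\psi})\,d_s(\tp)=\begin{cases}\pm2&\text{if $\pi\in\Pi_\psi(G)$ and }\eta\<\cdot,\pi\>=\epsilon_{\dot\psi},\\0&\text{otherwise.}\end{cases}\]
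For $\pi\in\Pi_\psi(G)$, exactly one $\eta$ falls under the first case. We choose the extension $\tp$ for which the sign is $+$. Fourier inversion then gives
\[d_s=\kappa(s)\,\Theta^-_{\psi,G}(s)\]
for all $s$. As $\kappa(s)\ne0$, the properties of $d_1$ and \eqref{eq:ds} prove parts 1 and 2.

Hypothesis \ref{hyp} now holds. By Theorem \ref{thm:atom}(2), the choice on $G^*$ is unique up to twisting by $\omega$. Part 2 with $s=1$ determines the choice on the other forms. The two choices differ because $\pi^0$ is fixed. This completes the induction. \qed

\section{Chapter 5: Proof of the Main Global Theorem}

\subsection{The multiplicity formula}

By Lemma \ref{lem:ind} and (U4), $L^2_{\disc,\psi}(\tG,\chi)$ is a sum over the $\tG(\A)^0$-orbits of automorphic members $\pi$. Each orbit contributes the representation induced from the stabilizer of $\pi$ in $\tG(\A)^0$.

Suppose first that some component of $\psi$ has odd dimension. It has a good summand of odd dimension at each non-split place, so $T(\psi)=\emptyset$. Each orbit then contributes the irreducible representation $\tp$. The constituents of $\tp|_{G(\A)}$ form two orbits. By \eqref{eq:det} their characters differ by $\det$, which is non-trivial on $S_\psi$. So exactly one orbit is automorphic if $\tp\in\Pi_{\tps}(\tG,\epsilon_\psi)$, and none otherwise.

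Suppose now that all components have even dimension. Choose arbitrary lifts at the places of $T(\psi)$. By Proposition \ref{pro:member} there is an automorphic member $\pi$, on some inner form, with $T(\pi)=T(\psi)$. Hence $\sigma_V(\psi)$ is defined for all finite $V\subset T(\psi)$ of even cardinality, and it is a homomorphism in $V$. It therefore has the form $\prod_{v\in V}e_v$, with signs $e_v$ that are unique up to a common sign.

Change the lift at each $v$ with $e_v=-1$. By \eqref{eq:coef} we now have $\sigma_V(\pi)=1$ for every automorphic member $\pi$ on every inner form. So the stabilizer of $\pi$ acts through $\bigotimes\tp_v$.

If $T(\pi)\ne\emptyset$, the constituents of $\tp|_{G(\A)}$ form one orbit, which contributes $\tp\oplus(\tp\otimes\omega)$. If $T(\pi)=\emptyset$, they form two orbits. Both are automorphic by \eqref{eq:det}, and each contributes $\tp\simeq\tp\otimes\omega$.

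This proves the formula. The uniqueness of $\tps$ is that of the $e_v$. The last assertion of Theorem \ref{thm:global} follows from (U4) and Lemma \ref{lem:ind}. \qed

\subsection{Two complements}

\begin{proof}[Proof of Corollary \ref{cor:two}]
A packet contains only one extension of a given $\pi$. So the multiplicity is at most two. It equals two when all components have even dimension and $T(\pi)=\emptyset$. As in Blasius's examples for $\mathrm{SL}(n)$ \cite{Bla}, the cause is a pair of global lifts that are locally equivalent everywhere.

Let $p\in F$ be a totally positive prime element, congruent to $1$ modulo a high power of $2$ and of the conductor of $E/F$. Put $K_1=F(\sqrt p)$ and $K=EK_1$, and let $K_2$ be the third quadratic subfield of $K$. The prime $(p)$ splits in $E$. The archimedean places, the places above $2$ and those ramified in $E$ split in $K_1$. All other places are unramified in $K$. So every place that does not split in $E$ splits in $K_1$ or in $K_2$.

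For $i=1,2$ choose a Hecke character $\xi_i$ of $K$ which is conjugate-symplectic for $K/K_i$. Choose them so that their automorphic inductions $\mu_i$ to $\GL(2)$ over $E$ are cuspidal and distinct. The $\mu_i$ are conjugate-symplectic for $E/F$. If $v$ does not split in $E$ but splits in $K_i$, then $\mu_{i,v}$ is a sum of two good characters.

Complete $\mu_1\boxplus\mu_2$ to a generic discrete parameter $\psi$ of rank $n$ by adding two-dimensional components. Then $T(\psi)=\emptyset$ and $\epsilon_\psi=1$. So the representation above $\bigotimes\pi_v^0$ has multiplicity two.
\end{proof}

\begin{pro}\label{pro:funct}
Let $\psi=\psi'\boxplus\psi''$ be separated at $v_1$, with all components of even dimension, and let $\chi=\chi'\chi''$. Take the families of Theorem \ref{thm:global}. After twisting $\tps$ by $\omega$ if necessary, $\tps_v$ is the transfer of $(\tps'_v,\tps''_v)$ at every $v\ne v_1$.
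\end{pro}
\begin{proof}
Let $s$ define the decomposition. For these families all the signs $\sigma_V$ equal $1$. Lemma \ref{lem:sep} gives $\kappa_V(s)=\kappa_\emptyset(s)$ and $c_V(\psi_s)=c_\emptyset(\psi_s)$ whenever $v_1\notin V$. By \eqref{eq:endo}, $\prod_{v\in V}t_v(s)=1$ for all such $V$. So $t_v(s)$ is constant on $T(\psi)\smallsetminus\{v_1\}$. Outside $T(\psi)$ the lift is unique.
\end{proof}

By (U2), $\psi$ is separated at any non-split real place where its infinitesimal character is regular and lies in $(\frac12+\Z)^n$.

\appendix
\section{Root numbers and the Aubert involution}

\subsection{The local root number character}

\begin{pro}\label{pro:member}
For every discrete $\psi$ there are a pure inner form $G$ and a member $\pi$ of the global packet with $\<\cdot,\pi\>=\epsilon_\psi$ and $T(\pi)=T(\psi)$.
\end{pro}

Let $\mathcal Z$ be the set of pairs $\{i,j\}$ with $b_i$ even, $b_j$ odd and $b_j<b_i$. The adjoint representation contains $\min(b_i,b_j)$ constituents attached to $\mu_i\otimes\mu_j^\vee$. They are symplectic exactly when $b_i\not\equiv b_j\pmod 2$. So Arthur's definition reads
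\[\epsilon_\psi(s)=\prod_{\{i,j\}\in\mathcal Z,\ s_i\ne s_j}\epsilon(\tfrac12,\mu_i\times\mu_j^\vee).\]

We compute local factors with an additive character of $\A_E/E$ that is trivial on $\A_F$. The factor of a conjugate self-dual representation is then $\pm1$, and that of $M\oplus M^\star$ is $1$ \cite[\S5]{GGP}. In particular split places and summands that are not good contribute nothing.

At a non-split place, write the good part of $\psi_v$ as $\bigoplus\delta_k\boxtimes S_{b_k}$, with $\delta_k$ irreducible, and define $\mathcal Z$ as before. Let $e_k\in S_{\psi_v}$ act by $-1$ on the $k$-th summand only. Put
\[\epsilon_v(e_k)=\prod_{l:\ \{k,l\}\in\mathcal Z}\epsilon_{kl},\]
where $\epsilon_{kl}=\epsilon_{lk}$ is the root number of $\delta_k\otimes\delta_l^\vee$, taken with $b_k$ even. This is a character of $\pi_0(S_{\psi_v})$ with $\epsilon_v(-1)=1$. It is trivial for almost all $v$, and $\prod_v\epsilon_v=\epsilon_\psi$.

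It thus suffices to find, at each non-split place, a member with character $\epsilon_v$ which is fixed when $\psi_v$ is even. The local forms will have trivial invariants, so they come from a global one. When $\epsilon_v=1$ we take $\pi^0$. By (U1) we may assume good parity, and we drop $v$ from $\psi_v$.

\subsection{Real places}

If $\psi$ is even, all $b_k$ are even and $\epsilon_v=1$. In general use the notation of (U2). For $b_k$ even, $\epsilon_{kl}$ is the sign of $t_k-t_l$, up to a sign that depends only on the additive character \cite[Prop.~2.1]{GGP2}. Hence
\[\epsilon_v(e_k)=f(b_k)\,(-1)^{\#\{l<k\,:\,\{k,l\}\in\mathcal Z\}}\]
for some function $f$.

Choose signs $r_1,r_2,\dots$. Give the $k$-th hermitian space an orthogonal basis $x_{k,j}$, $j\le b_k$, where $x_{k,j}$ has sign $r_j(-1)^{\#\{l<k:\,b_l\ge j\}}$. Then
\[(-1)^{q_k}=r_1\cdots r_{b_k}\,(-1)^{\sum_{l<k}\min(b_k,b_l)}.\]
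The integer $\min(b_k,b_l)+b_kb_l$ is odd exactly when $\{k,l\}\in\mathcal Z$. By (U2), a suitable choice of the $r_j$ therefore gives the character $\epsilon_v$.

It remains to see that this module $A_{\mathfrak q}(\lambda)$ is non-zero. Send $x_{k,j}$ to the preceding vector with the same $j$, or to zero if there is none. This operator lies in $\mathfrak u\cap\mathfrak p$, and its Jordan type is the transpose of $(b_k)$. So it lies in the Richardson orbit of $\mathfrak q$. The proper map $K\times_{Q\cap K}(\mathfrak u\cap\mathfrak p)\to\mathfrak p$ is therefore birational onto its image.

In the weakly fair range, Blattner's formula expresses the $K$-character of $A_{\mathfrak q}(\lambda)$ through the direct image of a line bundle under this map (or under the same map for the opposite parabolic). That direct image has generic rank one. An equivariant $K$-theory class on the nilpotent cone is determined by its $K$-character \cite{AV}, so the module is non-zero.

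\subsection{$p$-adic places}\label{ss:padic}

Write $\delta_k=\rho_k\boxtimes S_{a_k}$, and call $(\rho_k,a_k,b_k)$ a \emph{block}. Put $\zeta_{kl}=-1$ if $\rho_k\simeq\rho_l$, $a_k\not\equiv a_l\pmod2$, and both $\min(a_k,a_l)$ and $\min(b_k,b_l)$ are odd. Put $\zeta_{kl}=1$ otherwise.

Let $M=\rho_k\otimes\rho_l^\vee$. Then $\delta_k\otimes\delta_l^\vee$ has root number
\[\epsilon(M)^{a_ka_l}\det(-\mathrm{Frob}\,|\,M^{I_E})^{a_ka_l-\min(a_k,a_l)}.\]
The eigenvalues of Frobenius are stable under inversion. So the determinant is $-1$ if $\rho_k\simeq\rho_l$, and $1$ otherwise. In the first case, $b_k\not\equiv b_l$ forces $a_k\not\equiv a_l$. Hence
\begin{equation}\label{eq:eps}
\epsilon_v(e_k)=f(\rho_k,b_k)^{a_k}\prod_l\zeta_{kl}
\end{equation}
for some function $f$ with values $\pm1$.

We will find the same signs $\zeta_{kl}$ in the Aubert involution. The corresponding signs for self-dual representations go back to \cite{MW06}; see also \cite{Xu17}. We allow unitary groups of odd rank, for which (U1) and the first two assertions of (U3) hold as well. Parameters are twisted by a character when needed.

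Normalize the involution as $D=\sum_L(-1)^{\dim A_L}i_Lr_L$, so that it commutes with transfer \cite{Hir}. Then $D\Theta_\psi=\beta(\psi)\Theta_{\hp}$, with $\beta(\psi)=\beta(\hp)=\pm1$. Put
\[B(\psi',\psi'')=\beta(\psi'\oplus\psi'')\beta(\psi')\beta(\psi'').\]
As in \cite[\S4]{AGIKMS}, applying $D$ to the identities in (U1) gives
\begin{equation}\label{eq:dual}
\<s,\widehat\pi\>_\psi=B(\psi_+,\psi_-)\,\<s,\pi\>_{\hp},\qquad\pi\in\Pi_{\hp}.
\end{equation}
So $s\mapsto B(\psi_+,\psi_-)$ is a character. Applied to a sum of three parameters, this shows that $B$ is multiplicative in each variable. It remains to compute $B$ on two blocks.

Let $J_x$ be the Jacquet functor along $\rho|\cdot|^x$. It satisfies $DJ_x=-J_{-x}D$. It acts on induced representations by Tadi\'c's formula. On stable discrete characters it replaces $\rho\boxtimes S_{2x+1}$ by $\rho\boxtimes S_{2x-1}$ if $x>0$ and the former occurs, and it gives zero otherwise \cite{Moe07}, \cite[App.~C]{AGIKMS}. Consequently $J_x[\phi]$ is a non-negative combination of $[\phi']$, where $\phi'$ is obtained from $\phi$ by deleting one top $x$ and one bottom $-x$ of a segment.

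Let $\psi$ have at most two blocks. Let $\mathcal K$ be a set of blocks on the line of $\rho$, all with $a\ge2$. We assume that $\mathcal K$ is either one block whose $a$ is strictly the largest on the line, or two blocks with $|a-a'|\le1$. Let $\psi^\flat$ be obtained by replacing $a$ by $a-2$ in the blocks of $\mathcal K$.

Each block of $\mathcal K$ gives the $b$ numbers $\frac{a-b}2,\dots,\frac{a+b}2-1$. Let $m$ be their total number. Let $J^+$ apply the corresponding $J_x$ in increasing order of $x$, and let $J^-$ apply the $J_{-x}$ in the same order.

\begin{lem}\label{lem:low}
We have $J^+\Theta_\psi=(-1)^m\beta(\psi)\beta(\psi^\flat)\,c\,\Theta_{\psi^\flat}$ with $c>0$, and $c=1$ if $|\mathcal K|=1$. The coefficient of $\Theta_{\psi^\flat}$ is positive unless $\mathcal K$ is one block and the other block lies on the same line with $a'=a-1$.
\end{lem}
\begin{proof}
The exponents of $J^-$ form one or two segments of $\phi_{\hp}$. All other segments on the line have strictly larger centres. These segments are not linked, so their product $\delta$ is irreducible and generic.

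An initial piece of a segment has mean at least the centre of the segment. Consider the part of the Jacquet module of $I(\phi_{\hp})$ whose outer factors have the cuspidal supports of $\delta$ and $\delta^\star$. By the geometric lemma it is $\delta\otimes I(\phi_{\widehat{\psi^\flat}})\otimes\delta^\star$. For $\pi_{\hp}$, which embeds in $\delta\times\pi_{\widehat{\psi^\flat}}\times\delta^\star$, the same part is $\delta\otimes\pi_{\widehat{\psi^\flat}}\otimes\delta^\star$. No other constituent of $I(\phi_{\hp})$ can then produce this representation.

By (U3), $J^-\Theta_{\hp}=c\,\Theta_{\widehat{\psi^\flat}}$, where $c$ is the coefficient of $[\phi_{\widehat{\psi^\flat}}]$ in $J^-[\phi_{\hp}]$. This is positive, and it is $1$ for one segment. Applying $D$ gives the first assertion.

Now suppose that $[\phi_{\psi^\flat}]$ occurs in $J^+[\phi]$. Since the $x$ increase, each segment is cut at most once at each end. So $\phi$ arises from $\phi_{\psi^\flat}$ by lengthening segments, possibly empty ones, by at most $2$ each and by $2m$ in total. By convexity, the sum of $\ell^3-\ell$ over the lengths is largest when the $m$ longest segments on the line each grow by $2$.

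Outside the excluded case, this produces the lengths of $\phi_\psi$. So $N(\phi)\ge N(\phi_\psi)$, and no lower term of $\Theta_\psi$ contributes. The coefficient of $[\phi_{\psi^\flat}]$ in $J^+\Theta_\psi$ is thus that in $J^+[\phi_\psi]$, which is non-negative.
\end{proof}

\begin{lem}\label{lem:B}
For two blocks $\psi_k,\psi_l$ we have $B(\psi_k,\psi_l)=\zeta_{kl}$, unless $a_k,b_k,a_l,b_l$ are all odd. In that case $B(\psi_k,\psi_l)$ depends only on $\rho_k$ and $\rho_l$.
\end{lem}
\begin{proof}
Outside the excluded case of Lemma \ref{lem:low}, the passage to $\psi^\flat$ does not change $B$. It also preserves the parity of $\min(a_k,a_l)$ when the blocks are on one line. Since $\beta(\hp)=\beta(\psi)$, we may lower the $b$'s in the same way.

We continue until no move is possible. If a block disappears, then $B=1$, and $\zeta_{kl}=1$ as well. If all four integers are odd, both blocks end with $a=b=1$. Otherwise $\zeta_{kl}=-1$, and we end at
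\[\psi=(\rho,2,b)\oplus(\rho,1,b'),\qquad\{b,b'\}=\{1,2\}.\]
Here we apply Lemma \ref{lem:low} to the first block. It shows that $B$ is the coefficient of $[\phi_{\psi^\flat}]$ in $J^+\Theta_\psi$.

The module $I(\phi_\psi)$ has length two. So $\Theta_\psi=[\phi_\psi]+y[\phi_1]$, with $\phi_1$ tempered and $y=\pm1$. Write $\mathrm{St}$ for the representation with parameter $\rho\boxtimes S_2$, and $\Delta$ for the segment $[1,0]$.

If $b=1$, then $J^+=J_{1/2}$, $[\phi_\psi]=\rho|\cdot|^{1/2}\rtimes\Theta_{\rho\boxtimes S_2}$ and $[\phi_1]=\mathrm{St}\rtimes1$. If $b=2$, then $J^+=J_1J_0$, $[\phi_\psi]=\Delta\rtimes\Theta_\rho$ and $[\phi_1]=\rho\rtimes\Theta_{\rho\boxtimes S_3}$. In both cases $[\phi_{\psi^\flat}]$ occurs once in $J^+[\phi_\psi]$ and twice in $J^+[\phi_1]$. So $B=1+2y$. As $B=\pm1$, we get $B=-1$.
\end{proof}

By \eqref{eq:eps} and Lemma \ref{lem:B}, the quotient of $\epsilon_v$ by the character $s\mapsto B(\psi_+,\psi_-)$ has the form $e_k\mapsto f'(\rho_k,b_k)^{a_k}$. It is trivial at $-1$. The good summands of $\phi_{\hp}$ are the $\rho_k\boxtimes S_{b_k}$ with $a_k$ odd. So this quotient is the character of a member $\pi$ of the $L$-packet of $\phi_{\hp}$ on $G^*$.

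By \eqref{eq:dual}, the member $\widehat\pi\in\Pi_\psi(G^*)$ has character $\epsilon_v$. If $\psi$ is even, so is $\hp$. Then $\pi$ is fixed, and hence so is $\widehat\pi$. This proves Proposition \ref{pro:member}. \qed

\end{document}
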